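\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathcal I}
\newcommand{\pO}{\partial\Omega}

\begin{document}
\title[The $A_\infty$ condition in the Heisenberg groups]{Carleson measure estimates and the $A_\infty$ condition for harmonic measure in the Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the uniform domains with Ahlfors regular boundary in the Heisenberg group $\HH^n$ whose harmonic measure belongs to $A_\infty$, that is, in which the $L^p$ Dirichlet problem for the sub-Laplacian is solvable for some $p<\infty$. They are the chord-arc domains whose boundary satisfies the strong geometric lemma. For $n\ge2$ this includes every chord-arc domain, so Dahlberg's $A_\infty$ theorem holds above every intrinsic Lipschitz graph. For $n=1$ the theorem fails: we construct an intrinsic $C^1$ graph on which harmonic measure is singular, as caloric measure is in the example of Kaufman and Wu.
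\end{abstract}
\maketitle

\section{Introduction}

In this paper we determine when the Dirichlet problem for the sub-Laplacian on the Heisenberg group $\HH^n$ is solvable with data in some $L^p$, in uniform domains with Ahlfors regular boundary. Our starting point is the criterion that derives the $A_\infty$ property from a Carleson measure estimate for bounded solutions. It is due to Kenig, Kirchheim, Pipher and Toro \cite{KKPT} for elliptic operators, and to Dindo\v s, Petermichl and Pipher \cite{DPP} for parabolic operators in time-varying domains. The answer depends on $n$. For $n\ge2$ it is the same as for the Laplacian, and for $n=1$ it resembles the answer for the heat equation.

Dahlberg \cite{Da} proved that harmonic measure in a Euclidean Lipschitz domain is in $A_\infty$ with respect to surface measure. This extends to chord-arc domains \cite{DJ,Se}, and to no other uniform domains with Ahlfors regular boundary \cite{HMU,AHMNT}. Hunt asked for a version of Dahlberg's theorem for the heat equation above $\mathrm{Lip}(1,1/2)$ graphs, and Kaufman and Wu \cite{KW} showed that caloric measure can be singular there. Lewis and Murray \cite{LM} recovered the theorem under an additional condition in time, which amounts to a Carleson condition on $\beta$-numbers. That condition is necessary \cite{BHMN}; see \cite{BEFS} for a qualitative version.

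In $\HH^n$ the central variable scales like time, and the Lipschitz surfaces adapted to the geometry are the intrinsic Lipschitz graphs \cite{FS}. Harmonic measure is doubling in NTA domains \cite{CG}. It is in $A_\infty$ for smooth NTA domains with an outer ball condition \cite{CGN}, and Orponen and Villa \cite{OV} solved the $L^2$ Dirichlet problem in $\HH^1$ for intrinsic Lipschitz graphs that are invariant under vertical translations. To our knowledge the case of a general intrinsic Lipschitz graph has remained open for every $n$. The geometry of these graphs is better understood. Following Naor and Young \cite{NY1,NY2}, Chousionis, Li and Young showed that they satisfy the strong geometric lemma when $n\ge 2$ \cite{CLY1}. They also showed that in $\HH^1$ both this lemma and the $L^2$ bound for the Riesz transform can fail \cite{CLY2}.

We call a domain \emph{admissible} if it is uniform and its boundary is Ahlfors regular of dimension $2n+1$. We write $\sigma$ for surface measure, $\omega$ for harmonic measure, $\delta$ for the distance to the boundary and $\nabla$ for the horizontal gradient. All definitions are in Section 2. The following are our main results.

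\begin{theorem}\label{T1}
Let $\Omega\subset\HH^n$, $n\ge1$, be admissible. If $\Omega$ has exterior corkscrews and $\pO$ satisfies the strong geometric lemma, then every bounded harmonic function $u$ in $\Omega$ satisfies
\begin{equation}\label{CME}
\sup_{\Delta\subset\pO}\sigma(\Delta)^{-1}\int_{T(\Delta)}|\nabla u|^2\,\delta\le C\|u\|_{L^\infty}^2 .
\end{equation}
In any admissible domain, \eqref{CME} implies $\omega\in A_\infty(\sigma)$, and hence solvability of the $L^p$ Dirichlet problem for all large $p$.
\end{theorem}

\begin{theorem}\label{T2}
Let $\Omega\subset\HH^n$, $n\ge1$, be admissible. If $\omega\in A_\infty(\sigma)$, then $\Omega$ has exterior corkscrews and $\pO$ satisfies the strong geometric lemma.
\end{theorem}

Thus the geometric condition, the estimate \eqref{CME} and the $A_\infty$ property are equivalent, with control of the constants. When $n\ge2$ the strong geometric lemma can be dropped from the list.

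\begin{theorem}\label{T3}
Let $n\ge2$. An admissible domain in $\HH^n$ has $\omega\in A_\infty(\sigma)$ if and only if it is a chord-arc domain. In particular, the $L^p$ Dirichlet problem is solvable for all large $p$ in every intrinsic Lipschitz graph domain.
\end{theorem}

When $n=1$ it cannot be dropped, and it plays the part of the Lewis--Murray condition.

\begin{theorem}\label{T4}
There is an intrinsic Lipschitz graph domain in $\HH^1$ whose harmonic measure is singular with respect to $\sigma$. Its boundary can be chosen to be an intrinsic $C^1$ surface whose horizontal unit normal is as close to a constant as we wish.
\end{theorem}

The proof of \eqref{CME} is an integration by parts against a regularized distance, in the tradition of \cite{KP}. Commutators produce a vertical derivative, which we treat as one treats a time derivative. We then prove the criterion of \cite{KKPT,DPP} in this setting, using random signs as in \cite{GMT}.

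For Theorem \ref{T2} we need a square function estimate for the Hessian of the Green function. In $\R^n$ it follows from the harmonicity of the gradient \cite{HMU}, and for the heat equation from an integration by parts of Lewis and Nystr\"om \cite{LN}. In $\HH^n$ the horizontal gradient is not harmonic, and the extra term in Bochner's formula has the wrong sign. The main new step, Lemma \ref{L:id}, finds a combination of four exact divergences that is positive. As in \cite{BG}, it involves the gradient of the vertical derivative. The graph in Theorem \ref{T4} is built from the elongated bumps introduced in \cite{NY2} and used in \cite{CLY2}.

We do not address the range of $p$. In particular, we do not claim that $p=2$ is allowed in Theorem \ref{T3}.

\section{Preliminaries}

\subsection{The Heisenberg group.}
Let $J$ be the standard symplectic matrix on $\R^{2n}$, so that $J^T=-J=J^{-1}$. The group $\HH^n$ is $\R^{2n}\times\R$ with the product $(x,z)(x',z')=(x+x',z+z'+\frac12x\cdot Jx')$. Its left invariant fields $X_1,\dots,X_{2n}$ and $Z=\partial_z$ satisfy
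\[
[X_k,X_l]=J_{kl}Z,\qquad [X_k,Z]=0,
\]
and are skew-adjoint for Lebesgue measure. We write $\nabla u=(X_ku)_k$, $\di V=\sum_kX_kV_k$ and $L=\di\nabla$. A function is \emph{harmonic} if $Lu=0$.

Distances and balls refer to the Carnot--Carath\'eodory metric $\varrho$, which is geodesic and left invariant. We put $m=2n+1$, so that $|B(p,r)|=cr^{m+1}$. If $e\in\R^{2n}$ is a unit vector and $s>0$, the group law gives
\begin{equation}\label{conj}
\varrho\big(p\,(se,0),\,q\,(se,0)\big)\lesssim\varrho(p,q)+\sqrt{s\,\varrho(p,q)}.
\end{equation}
By an \emph{affine function} we mean $\ell(x,z)=a\cdot x+c$. It is harmonic and $|a|$-Lipschitz, and $\nabla\ell=a$. If $|a|=1$, then $|\ell|$ is the distance to the vertical plane $\{\ell=0\}$.

\subsection{Admissible domains.}
Let $\Omega$ be a domain that is either bounded or has unbounded boundary. Let $\sigma$ be the restriction of $\mathcal H^m$ to $\pO$, and let $\delta(p)=\dist(p,\pO)$. For $\xi\in\pO$ and $0<r<\diam\pO$, set $\Delta=\Delta(\xi,r)=B(\xi,r)\cap\pO$ and $T(\Delta)=B(\xi,r)\cap\Omega$.

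\begin{definition}
The domain $\Omega$ is \emph{admissible} with character $C_0$ if
\begin{enumerate}
\item[(i)] $C_0^{-1}r^m\le\sigma(\Delta(\xi,r))\le C_0r^m$ for all surface balls;
\item[(ii)] any $p,q\in\Omega$ are joined by a curve of length at most $C_0\varrho(p,q)$, along which $C_0\delta$ is at least the length of the shorter of the two arcs leading to $p$ and $q$.
\end{enumerate}
It has \emph{exterior corkscrews} if each $B(\xi,r)\setminus\Omega$ contains a ball of radius $cr$. An admissible domain with exterior corkscrews is a \emph{chord-arc domain}.
\end{definition}

By (ii), each $T(\Delta(\xi,r))$ contains a \emph{corkscrew point} $V(\xi,r)$ at which $\delta\gtrsim r$. Implicit constants may depend on $n$, on $C_0$ and on the constants in the hypotheses. If $\Omega$ is bounded, it suffices to verify each of the conditions in this paper for radii that are small compared with $\diam\Omega$, and we shall do so without comment.

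\begin{definition}
Let
\[
\beta(\xi,r)^2=\inf_\ell\; r^{-m-2}\int_{\Delta(\xi,r)}\ell^2\,d\sigma,
\]
where $\ell$ ranges over affine functions with $|\nabla\ell|=1$. The \emph{strong geometric lemma} holds if
\begin{equation}\label{SGL}
\int_{\Delta(\xi_0,R)}\int_0^R\beta(\xi,r)^2\,\frac{dr}r\,d\sigma(\xi)\le CR^m\qquad\text{for all }\Delta(\xi_0,R).
\end{equation}
\end{definition}

\begin{definition}
An open set $\emptyset\ne\Omega\ne\HH^n$ is an \emph{intrinsic Lipschitz graph domain} if, for some $\lambda\in(0,1)$,
\[
\overline\Omega\cdot\mathcal C_\lambda\subset\Omega,\qquad \mathcal C_\lambda=\{p=(x,z):x_1>\lambda\varrho(0,p)\}.
\]
\end{definition}

These are the domains lying above the entire intrinsic Lipschitz graphs of \cite{FS}. Let $\pi$ be the projection onto $\{x_1=0\}$ along the integral lines of $X_1$. The following facts are well known.

\begin{lemma}\label{L:graph}
An intrinsic Lipschitz graph domain is a chord-arc domain. Moreover $\sigma(F)\approx|\pi(F)|$ for Borel sets $F\subset\pO$, and $\pi(B(\xi,cr))\subset\pi(\Delta(\xi,r))$. The constants depend only on $n$ and $\lambda$.
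\end{lemma}

\begin{proof}
For $p\in\overline\Omega$ and $s>0$, the point $p\,(se_1,0)$ lies in $\Omega$ at distance $\gtrsim s$ from $\pO$. The same holds for the complement, with $-e_1$. This gives exterior corkscrews. To join $p$ to $q$, move both along $X_1$ for a time $K\varrho(p,q)$. By \eqref{conj}, for large $K$ a geodesic between the endpoints completes a curve as in (ii).

Each $X_1$-line meets $\pO$ exactly once, and a line through $B(\xi,cr)$ does so in $B(\xi,r)$. Since $|\pi(B(\xi,r))|=c_nr^m$, the measure $F\mapsto|\pi(F)|$ is Ahlfors regular on $\pO$. It is therefore comparable to $\sigma$.
\end{proof}

\subsection{The $A_\infty$ condition and $L^p$ solvability.}
Let $\omega^p$ be the harmonic measure of $\Omega$ with pole $p$, and let $G$ be the Green function. Throughout, $C_1$ is a large constant depending on $n$ and $C_0$.

\begin{definition}\label{D:A}
We write $\omega\in A_\infty(\sigma)$ if for each $\varepsilon>0$ there is $\eta>0$ such that, for all $\Delta=\Delta(\xi,r)$, all $p_0\in\Omega\setminus B(\xi,C_1r)$ and all Borel $F\subset\Delta$,
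\[
\omega^{p_0}(F)\le\eta\,\omega^{p_0}(\Delta)\quad\Longrightarrow\quad\sigma(F)\le\varepsilon\,\sigma(\Delta).
\]
\end{definition}

\noindent{\it Remark.} By Lemma \ref{L:bdry} below, this does not depend on the choice of $C_1$, and both measures are doubling. The usual consequences follow as in the Euclidean case (see \cite{ST,CG}). The two measures are mutually absolutely continuous, and $d\omega/d\sigma$ satisfies a reverse H\"older inequality. Equivalently, the \emph{$L^p$ Dirichlet problem is solvable} for large $p$: the nontangential maximal function of the solution with data $f\in C_c(\pO)$ has $L^p(\sigma)$ norm at most $C\|f\|_{L^p(\sigma)}$.

\section{Basic results and interior estimates}

From now on $\Omega$ is admissible. We use Harnack's inequality freely, together with the following estimates.

\begin{lemma}[Interior estimates]\label{L:int}
If $v$ is harmonic in $B(p,3r)$, then for $k\ge j$ and $j=0,1,2$,
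\[
r^{k}\sup_{B(p,2r)}|\nabla^kv|\le C_k\,r^j\Big(r^{-m-1}\int_{B(p,3r)}|\nabla^jv|^2\Big)^{1/2}.
\]
\end{lemma}

The case $j=0$ follows from hypoellipticity and scaling \cite{BLU}. For the others, subtract a constant or an affine function and use the Poincar\'e inequality \cite{Je}. Note that $|Zv|\lesssim|\nabla^2v|$.

\begin{lemma}[Boundary estimates]\label{L:bdry}
There is $\gamma>0$ such that the following hold for $\Delta=\Delta(\xi,r)$ and $p_0\in\Omega\setminus B(\xi,C_1r)$.
\begin{enumerate}
\item[a)] $\omega^p(\pO\setminus\Delta)\lesssim(\varrho(p,\xi)/r)^\gamma$ for $p\in\Omega$.
\item[b)] $\omega^{p_0}(\Delta(\xi,2r))\approx\omega^{p_0}(\Delta)\approx r^{m-1}G(p_0,V(\xi,r))\lesssim (r/\varrho(p_0,\xi))^{m-1}$.
\item[c)] $\omega^{V(\xi,r)}(F)\approx\omega^{p_0}(F)/\omega^{p_0}(\Delta)$ for Borel $F\subset\Delta$.
\end{enumerate}
\end{lemma}

For bounded NTA domains see \cite{CG}. In general, the fundamental solution is comparable to $\varrho^{1-m}$, so the potential of $\sigma|_\Delta$ is $O(r)$ and $\Delta$ has capacity $\gtrsim r^{m-1}$. Parts a) and b) hold in uniform domains under this capacity density condition \cite{KM}. Part c) follows from b), applied to small balls, and the boundary Harnack principle in uniform domains \cite{GS}.

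We fix dyadic cubes $Q$ on $\pO$, each generation of which is a partition \cite{HK}. They satisfy $\Delta(\xi_Q,cr_Q)\subset Q\subset\Delta(\xi_Q,r_Q)$.

\begin{lemma}[{\cite[Lemma IV.1.12]{DS}}]\label{L:JN}
Let $a_Q\ge0$. Suppose that in each cube $Q_0$ the function $\sum_{Q\subset Q_0}a_Q1_Q$ is at most $N$ on a set of measure at least $\eta\sigma(Q_0)$. Then $\sum_{Q\subset Q_0}a_Q\sigma(Q)\le C(N,\eta)\sigma(Q_0)$ for all $Q_0$.
\end{lemma}

We also fix a Whitney cover of $\Omega$ by balls $B_i=B(p_i,r_i)$, $i\ge1$, where $r_i=\delta_i/20$ and $\delta_i=\delta(p_i)$, such that the balls $10B_i$ have bounded overlap. Let $\xi_i$ be a boundary point nearest to $p_i$. Let $\varphi_i\in C_c^\infty(2B_i)$ be a nonnegative partition of unity with $|\nabla^k\varphi_i|\lesssim r_i^{-k}$. Indices $i,j$ are \emph{neighbors}, $i\sim j$, if $4B_i$ meets $4B_j$.

For a finite set $\I$ of indices, let $\partial_k\I$ consist of the indices that are within $k$ steps of both $\I$ and its complement. Put $\chi_\I=\sum_{i\in\I}\varphi_i$. Then $\chi_\I=1$ on $4B_i$ for $i\in\I\setminus\partial_1\I$. If $|V|\le1$ and $|h|\le\delta$ on the support of $\chi_\I$, integration by parts gives
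\begin{equation}\label{edge}
\Big|\int\chi_\I\,\di V\Big|+\Big|\int\chi_\I\,Zh\Big|\lesssim\sum_{i\in\partial_1\I}r_i^m .
\end{equation}

\begin{lemma}[Sawtooth regions]\label{L:saw}
Let $\emptyset\ne E\subset\Delta(\xi_0,R)$, $K\ge100$ and $\varepsilon>0$. The set
\[
\I=\I(E,K,\varepsilon)=\{i:\ \max(\varepsilon,\dist(p_i,E))\le Kr_i\le R\}
\]
satisfies $\sum_{i\in\partial_k\I}r_i^m\le C(K,k)R^m$.
\end{lemma}

\begin{proof}
Each index has boundedly many neighbors, all of comparable radius. So it suffices to sum over those $j\notin\I$ that have a neighbor in $\I$. Boundedly many of them have $Kr_j>R$. For the others, the $1$-Lipschitz function $h=\max(\varepsilon,\dist(\cdot,E))$ satisfies $Kr_j<h(p_j)\lesssim Kr_j$, so $h\approx Kr_j$ on $\Delta(\xi_j,r_j)$. These surface balls therefore have bounded overlap, and they lie in $\Delta(\xi_0,CR)$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

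We first assume that $\Omega$ has exterior corkscrews and satisfies \eqref{SGL}, and we prove \eqref{CME}. Let $K_1$ be large and then $\varepsilon_1$ small. Put $\beta_i=\beta(\xi_i,K_1\delta_i)$, and let $\ell_i$ attain the infimum defining $\beta_i$, with its sign chosen so that $\ell_i(p_i)\ge0$. Call $i$ \emph{flat} if $\beta_i\le\varepsilon_1$.

\begin{lemma}\label{L:planes}
If $i$ is flat, then $\delta_i/2\le\ell_i(p_i)\le2\delta_i$. If $i\sim j$ are both flat, then
\[
|\nabla(\ell_i-\ell_j)|+r_i^{-1}\sup_{4B_i}|\ell_i-\ell_j|\le C(\beta_i+\beta_j),
\]
with $C$ independent of $\varepsilon_1$.
\end{lemma}

\begin{proof}
Since $\ell_i$ is $1$-Lipschitz and $\sigma$ is Ahlfors regular, $|\ell_i|\le\varepsilon'\delta_i$ on $\Delta(\xi_i,K_1\delta_i/2)$, where $\varepsilon'\to0$ as $\varepsilon_1\to0$. This gives the upper bound for $\ell_i(p_i)$.

Take two points of $B(\xi_i,2\delta_i)$ at which $\ell_i>\varepsilon'\delta_i$. Move both in the direction $\nabla\ell_i$ for a time $K_1\delta_i/10$, and join the endpoints by a geodesic. By \eqref{conj}, the resulting path stays in $B(\xi_i,K_1\delta_i/2)\cap\{\ell_i>\varepsilon'\delta_i\}$, so it avoids $\pO$. The same applies to $-\ell_i$. If $\ell_i(p_i)<\delta_i/2$, then $B(p_i,\delta_i)\subset\Omega$ meets both sides of the slab $\{|\ell_i|\le\varepsilon'\delta_i\}$. It follows that every point of $B(\xi_i,2\delta_i)$ outside the slab is in $\Omega$. For small $\varepsilon'$ this contradicts the exterior corkscrew condition.

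Now let $\bar\beta=\beta_i+\beta_j$. Label the two functions $\ell_i\pm\ell_j$ as $\ell',\ell''$ in such a way that $|\nabla\ell''|\ge\sqrt2$. Their gradients are orthogonal, and both functions are $O(\bar\beta\delta_i)$ on half of $\Delta(\xi_i,\delta_i)$. Suppose that $|\nabla\ell'|>\bar\beta/\eta$, where $\eta\ge\varepsilon_1$. Then this half lies within $C\eta\delta_i$ of two orthogonal vertical planes. By a volume count it is covered by $C\eta^{1-m}$ balls of radius $\eta\delta_i$, so its measure is at most $C\eta\delta_i^m$. This is impossible if $\eta$ is a small constant. Hence $|\nabla\ell'|\lesssim\bar\beta$, and $|\ell'|\lesssim\bar\beta\delta_i$ on $4B_i$. Finally $\ell_i+\ell_j\gtrsim\delta_i$ on $4B_i\cap4B_j$, so $\ell'=\ell_i-\ell_j$.
\end{proof}

Fix $\Delta=\Delta(\xi_0,R)$ and a harmonic function $u$ with $|u|\le1$. Let $\I_0=\I(\Delta,100,\varepsilon)$, and let $\I$ consist of those $i\in\I_0$ all of whose neighbors are flat. (Each index is its own neighbor.) Put $\chi=\chi_\I$ and $\tilde\beta_i=\max_{j\sim i}\beta_j$.

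We have $\tilde\beta_i\lesssim\beta(\xi,r)$ for $\xi\in\Delta(\xi_i,\delta_i)$ and $4K_1\delta_i\le r\le8K_1\delta_i$. So \eqref{SGL}, Chebyshev's inequality and Lemma \ref{L:saw} give
\begin{equation}\label{pack}
\sum_{\I_0}\tilde\beta_i^2r_i^m+\sum_{\I_0\setminus\I}r_i^m+\sum_{\partial_1\I}r_i^m\lesssim R^m .
\end{equation}

Define $d=\sum_j\varphi_j\ell_j$ and $b=\sum_{i\in\I}\tilde\beta_i1_{2B_i}$. For a function $h$, write $[h]=\delta|\nabla h|+\delta^2|Zh|$. If $i\in\I$, then $d=\ell_i+\sum_{j\sim i}\varphi_j(\ell_j-\ell_i)$ on $2B_i$. By Lemma \ref{L:planes}, for small $\varepsilon_1$, on the support of $\chi$ we have $d\approx\delta$ and $\frac12\le|\nabla d|\le2$. Moreover $\kappa=|\nabla d|^{-1}$ and $\nu=\kappa\nabla d$ satisfy
\[
[\kappa]+[\nu]+\delta|Zd|\lesssim b\lesssim1 .
\]
Also $[u]\lesssim1$, by Lemma \ref{L:int}. Let us write $h_1\equiv h_2$ when
\[
\Big|\int\chi(h_1-h_2)\Big|\lesssim R^m+\int\chi\,\frac{b\,(b+[u])}\delta .
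\]
By \eqref{edge} and \eqref{pack}, $\di V\equiv0$ if $|V|\lesssim1$, and $Zh\equiv0$ if $|h|\lesssim\delta$.

Let $F=u^2/2$, so that $LF=|\nabla u|^2$. Then
\begin{equation}\label{first}
\kappa d\,|\nabla u|^2=\di(\kappa d\,\nabla F)-\nu\cdot\nabla F-d\,\nabla\kappa\cdot\nabla F\equiv F\di\nu .
\end{equation}
Since $|\nu|=1$, we have $\sum_k\nu_kX_l\nu_k=0$, and hence
\[
F\di\nu=\sum_{k,l}F\kappa\nu_l\,\big(X_ld\,X_k\nu_k-X_kd\,X_l\nu_k\big).
\]
Consider one term, and put $f=F\kappa\nu_l$ and $h=\nu_k$. Then $|f|\lesssim1$, $[f]\lesssim b+[u]$ and $[h]\lesssim b$. We compute
\begin{align*}
f(X_ld\,X_kh-X_kd\,X_lh)&=X_l(d\,fX_kh)-X_k(d\,fX_lh)\\
&\quad-d\,(X_lfX_kh-X_kfX_lh)-J_{lk}\,d\,fZh\ \equiv\ -J_{lk}\,d\,fZh .
\end{align*}
To treat the vertical derivative, let $q=d^2/2$ and $f_s=f\kappa\nu_s$, so that $d\,f=\sum_sf_sX_sq$. As $Z$ commutes with $X_s$,
\[
f_s\,X_sq\,Zh=X_s(f_s\,q\,Zh)-Z(f_s\,q\,X_sh)+f_s\,Zq\,X_sh+q\,(Zf_s\,X_sh-X_sf_s\,Zh).
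\]
Here $|f_sqZh|\lesssim1$ and $|f_sqX_sh|\lesssim\delta$, and the last two terms are $O(b(b+[u])/\delta)$. Thus $F\di\nu\equiv0$.

Let $\mathcal E=\int\chi\,\delta|\nabla u|^2$, which is finite. By Lemma \ref{L:int} and \eqref{pack}, $\int\chi[u]^2/\delta\lesssim\mathcal E+R^m$ and $\int\chi\,b^2/\delta\lesssim R^m$. So \eqref{first} yields $\mathcal E\lesssim R^m+(R^m\mathcal E)^{1/2}$, that is, $\mathcal E\lesssim R^m$. The balls $2B_i$ with $i\in\I_0\setminus\I$ contribute $O(R^m)$ to $\int\delta|\nabla u|^2$, again by \eqref{pack}. Letting $\varepsilon\to0$, we obtain the bound on $T(\Delta(\xi_0,R/20))$. This proves \eqref{CME}.

\medskip
We turn to the second assertion. Assume \eqref{CME}, and let $\Delta$ and $\omega=\omega^{p_0}$ be as in Definition \ref{D:A}. Cover $\Delta$ by boundedly many dyadic cubes $Q_0$ of comparable size. By doubling, it suffices to find $\eta\in(0,1)$ such that, for all $N\ge2$ and Borel $F\subset Q_0$,
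\begin{equation}\label{goal}
\omega(F)<\eta^N\omega(Q_0)\quad\Longrightarrow\quad(N-1)\,\sigma(F)\lesssim\sigma(Q_0).
\end{equation}
By outer regularity we may assume that $F$ is a union of dyadic cubes.

For $1\le k\le N$, let $\mathcal F_k$ be the family of maximal cubes $Q\subset Q_0$ with $\omega(F\cap Q)>\eta^k\omega(Q)$, and let $O_k$ be their union. Then $F\subset O_1\subset\dots\subset O_N$. For $Q\in\mathcal F_k$ with $k\ge2$, maximality and doubling give
\[
\omega(Q\cap O_{k-1})\le\eta^{1-k}\omega(F\cap Q)\lesssim\eta\,\omega(Q).
\]
Take $\eta$ small, so that the families $\mathcal F_k$ are disjoint. The sets $E_Q=Q\setminus O_{k-1}$, for $Q\in\mathcal F_k$ and $2\le k\le N$, are then pairwise disjoint. Let $u_Q(p)=\omega^p(E_Q)$.

Consider the points $p'=V(\xi_Q,\theta r_Q)$ and $p''=V(\xi_Q,r_Q/\theta)$. By Lemma \ref{L:bdry} a) and b), we can fix $\theta$ so that $\omega^{p'}(Q)\ge\frac34$ and $\omega^{p''}(Q)\le\frac14$. By part c) and Harnack's inequality, $\omega^{p'}(Q\cap O_{k-1})\le C(\theta)\eta\le\frac14$ for small $\eta$. Hence $u_Q(p')-u_Q(p'')\ge\frac14$. Apply Lemma \ref{L:int} along a chain of Whitney balls from $p'$ to $p''$. With $T=T(\Delta(\xi_{Q_0},Cr_{Q_0}))$, we get
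\[
\sigma(Q)\lesssim\int_T|\nabla u_Q|^2\delta .
\]
Every finite sum $\sum\pm u_Q$ is harmonic and bounded by $1$. Applying \eqref{CME} to it and averaging over the signs, we find
\[
(N-1)\sigma(F)\le\sum_{k=2}^N\sum_{Q\in\mathcal F_k}\sigma(Q)\lesssim\sum_Q\int_T|\nabla u_Q|^2\delta\lesssim\sigma(Q_0).
\]
This is \eqref{goal}. \qed

\section{Proof of Theorem \ref{T2}}

We prove a local statement, which will also be used for Theorem \ref{T4}.

\begin{proposition}\label{P:loc}
Let $\Delta=\Delta(\xi_0,R)$, $p_0\in\Omega\setminus B(\xi_0,C_1R)$ and $\omega=\omega^{p_0}$. Let $E\subset\Delta$ be a nonempty Borel set such that
\begin{equation}\label{dens}
\frac1M\le\frac{\omega(\Delta(\xi,r))}{\sigma(\Delta(\xi,r))}\cdot\frac{\sigma(\Delta)}{\omega(\Delta)}\le M\qquad(\xi\in E,\ 0<r\le R).
\end{equation}
Then
\begin{equation}\label{dini}
\int_E\int_0^R\beta(\xi,r)^2\,\frac{dr}r\,d\sigma(\xi)\le C(M)R^m .
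\end{equation}
If also $\sigma(E)\ge\sigma(\Delta)/2$, then $B(\xi_0,2R)\setminus\Omega$ contains a ball of radius $c(M)R$.
\end{proposition}

The theorem follows quickly from this. Suppose $\omega\in A_\infty(\sigma)$. By the weak type estimates for the maximal functions of $\sigma$ and of $\omega$, the upper bound in \eqref{dens} fails on a set of $\sigma$-measure at most $C\sigma(\Delta)/M$, and the lower bound fails on a set of $\omega$-measure at most $C\omega(\Delta)/M$. So for a fixed large $M$, every $\Delta$ contains a set $E$ satisfying \eqref{dens} with $\sigma(E)\ge\sigma(\Delta)/2$. This gives exterior corkscrews.

Next let $a_Q=\beta(\xi_Q,2r_Q)^2$. For $\xi\in Q$ we have $\beta(\xi,r)^2\lesssim a_Q$ when $cr_Q\le r\le r_Q$, and $a_Q\lesssim\beta(\xi,r)^2$ when $4r_Q\le r\le8r_Q$. Applying \eqref{dini} to a surface ball inside $Q_0$, we see that the hypothesis of Lemma \ref{L:JN} holds. Its conclusion gives \eqref{SGL}.

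The proposition rests on the following lemma, whose proof is at the end of the section.

\begin{lemma}\label{L:id}
Let $u>0$ be harmonic in an open set. Suppose that $|\nabla^ku|\le C_2\,u^{1-k}$ for $k=1,2,3$. Then there is a smooth horizontal field $V$ with $|V|\le C(n,C_2)$ and
\[
u\,|\nabla u|^2\,|\nabla^2u|^2\le\di V .
\]
\end{lemma}

\noindent{\it Proof of Proposition \ref{P:loc}.} Constants may now depend on $M$. Let
\[
u=\frac{\sigma(\Delta)}{\omega(\Delta)}\,G(p_0,\cdot),\qquad b_i=r_i\sup_{2B_i}|\nabla^2u| .
\]
By Lemma \ref{L:bdry} b) and \eqref{dens}, $u(V(\xi,r))\approx r$ for $\xi\in E$ and $r\le R$.

\smallskip
{\it Step 1.} We claim that for each $K\ge100$ and $\I=\I(E,K,\varepsilon)$,
\begin{equation}\label{bsum}
\sum_{i\in\I}b_i^2r_i^m\le C(K)R^m ,
\end{equation}
uniformly in $\varepsilon$. In this step constants also depend on $K$.

By Harnack's inequality and Lemma \ref{L:int}, $u\approx\delta$ and $|\nabla^ku|\lesssim\delta^{1-k}$ on $4B_i$ for $i\in\I$. In particular $b_i\lesssim1$. Put $P=|\nabla u|^2$. Lemma \ref{L:id}, \eqref{edge} and Lemma \ref{L:saw} give
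\begin{equation}\label{wsq}
\int\chi_\I\,\delta\,P\,|\nabla^2u|^2\lesssim R^m .
\end{equation}
It remains to remove the weight $P$.

Given $i\in\I$, choose $\xi\in E$ with $\varrho(p_i,\xi)\le2Kr_i$. For a small fixed $\theta$, the point $p'=V(\xi,\theta r_i)$ satisfies $u(p')\le u(p_i)/2$. Join $p_i$ to $p'$ by a chain of at most $k=k(M,K)$ Whitney balls $B_j$, in which consecutive balls intersect. The indices in $\partial_{k+1}\I$ contribute $O(R^m)$ to \eqref{bsum}, so assume that $i\notin\partial_{k+1}\I$. Then $\chi_\I=1$ on the union $W_i$ of the balls $4B_j$ of the chain. Since $u$ drops by $\gtrsim r_i$ along the chain, $P\ge c>0$ at some point of it. Let
\[
t_i^2=r_i^{-m}\int_{W_i}\delta\,P\,|\nabla^2u|^2 .
\]
On $W_i$ we have $|\nabla P|^2\le4P|\nabla^2u|^2$ and $|\nabla^2P|\lesssim r_i^{-2}$. Consequently $r_i|\nabla P|$ is bounded by a constant times a positive power of $t_i$ on the balls $3B_j$. If $t_i$ is below a small constant, it follows that $P\ge c/2$ on $3B_i$, and Lemma \ref{L:int} gives $b_i\lesssim t_i$. Otherwise $b_i\lesssim1\lesssim t_i$. The sets $W_i$ have bounded overlap, so \eqref{bsum} follows from \eqref{wsq}.

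Letting $\varepsilon\to0$, we obtain \eqref{bsum} for the set $\I_K=\{i:\dist(p_i,E)\le Kr_i\le R\}$.

\smallskip
{\it Step 2.} Let $A_i$ be the affine function that has the same value and gradient as $u$ at $p_i$. Integrating along geodesics from $p_i$, we get $|u-A_i|+r_i|\nabla(u-A_i)|\lesssim b_ir_i$ on $2B_i$. If $B_i$ meets $B_j$, it follows that
\begin{equation}\label{tel}
|A_i(p)-A_j(p)|\lesssim(b_i+b_j)\big(r_i+\varrho(p,p_i)\big)\qquad\text{for all }p\in\HH^n .
\end{equation}

Fix $\xi\in E$ and $r\le cR$. Let $A=A_{i_0}$, where $B_{i_0}$ contains $V(\xi,r)$. Then $A(p_{i_0})\approx r$ and $|\nabla A|\lesssim1$. Given $w\in\Delta(\xi,r)$, put $h(w)=\dist(w,E)<r$. Join $B_{i_0}$ by a chain of Whitney balls to the successive points $V(w,2^{-k}r)$, stopping when $2^{-k}r\approx h(w)$. If $h(w)=0$ we never stop.

This chain has boundedly many balls of each dyadic size. They satisfy $r_j\lesssim r$ and $\varrho(p_j,w)\le Cr_j$, and their indices lie in $\I_K$ for a fixed $K$. Each of them has $|A_j(w)|\lesssim r_j$. Summing \eqref{tel} along the chain and using the Cauchy--Schwarz inequality, we obtain
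\[
\frac{|A(w)|^2}{r^2}\lesssim\frac{h(w)^2}{r^2}+\sum_{j\in\I_K,\ r_j\lesssim r,\ \varrho(p_j,w)\le Cr_j}b_j^2\,\frac{r_j}r .
\]
Let $S(\xi,r)^2$ be the average of the left side over $w\in\Delta(\xi,r)$. If $S(\xi,r)$ is small, then $|A(w)|\le A(p_{i_0})/2$ at some such $w$, and so $|\nabla A|\gtrsim1$. Testing with $A/|\nabla A|$ gives $\beta(\xi,r)\lesssim S(\xi,r)$. If $S(\xi,r)$ is not small, this inequality holds because $\beta\lesssim1$. By Fubini's theorem,
\[
\int_E\int_0^{cR}\beta^2\,\frac{dr}r\,d\sigma\lesssim\int_{\Delta(\xi_0,2R)}\int_{h(w)}^\infty\frac{h(w)^2}{r^2}\,\frac{dr}r\,d\sigma(w)+\sum_{j\in\I_K}b_j^2r_j^m\lesssim R^m .
\]
The scales $cR<r<R$ contribute $O(R^m)$. This proves \eqref{dini}.

\smallskip
{\it Step 3.} Assume that $\sigma(E)\ge\sigma(\Delta)/2$. Let $\theta>0$ be small, and put
\[
\mathcal W(\xi,r)=\{j:\ \varrho(p_j,\xi)\le Cr,\ r_j\ge\theta r/C\}
\]
with $C$ a large constant. For $\xi\in E$ and $r\le c(\theta)R$, this set is contained in $\I_K$ with $K=K(\theta)$. By \eqref{bsum},
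\[
\int_E\int_0^{c(\theta)R}\sum_{j\in\mathcal W(\xi,r)}b_j^2\,\frac{dr}r\,d\sigma(\xi)\le C(\theta)R^m .
\]
So for each $\eta>0$ there are $\xi\in E$ and $r\in[c(\theta,\eta)R,\,c(\theta)R]$ such that $b_j\le\eta$ for all $j\in\mathcal W(\xi,r)$.

Let $A$ be the affine function of Step 2 for this pair. Every $p\in\Omega\cap B(\xi,2r)$ with $\delta(p)\gtrsim\theta r$ is joined to $B_{i_0}$ by a chain of at most $C(\theta)$ balls from $\mathcal W(\xi,r)$. By \eqref{tel}, we can choose $\eta=\eta(\theta)$ so that $|u(p)-A(p)|\le\theta r$ at all such points.

In the rest of the argument the constants do not depend on $\theta$. Taking $p=V(\xi,\theta r)$ gives $|A(\xi)|\lesssim\theta r$. Since $A(p_{i_0})\approx r$, we get $|\nabla A|\approx1$ for small $\theta$. Every point of $\Omega\cap B(\xi,r)$ is within $C\theta r$ of a point $p$ as above, and $u(p)>0$. Hence $A\ge-C\theta r$ on $\Omega\cap B(\xi,r)$. For small $\theta$, the set $B(\xi,r)\cap\{A<-C\theta r\}$ contains a ball of radius $r/8$, and this ball misses $\Omega$. \qed

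\medskip
\noindent{\it Proof of Lemma \ref{L:id}.} Write $g=\nabla u$, $P=|g|^2$, $\zeta=Zu$ and $H_{kl}=X_lX_ku$. The commutation relations give $\di(J\nabla h)=nZh$ for every smooth $h$, and
\[
H-H^T=-\zeta J,\qquad L\zeta=0,\qquad Lg=-2J\nabla\zeta .
\]
Therefore
\[
\nabla P=2H^Tg,\qquad ZP=2g\cdot\nabla\zeta,\qquad LP=2|H|^2+4Jg\cdot\nabla\zeta .
\]
Consider the four expressions
\begin{align*}
I_0&=u\big(P|H|^2+\tfrac12|\nabla P|^2-2\zeta\,Jg\cdot\nabla P-2nP\zeta^2\big),\\
I_1&=\tfrac12u^2J\nabla P\cdot\nabla\zeta-u\zeta\,Jg\cdot\nabla P-n\,uP\zeta^2,\\
I_2&=u^3|\nabla\zeta|^2-3uP\zeta^2,\\
I_3&=u^2\zeta\,g\cdot\nabla\zeta+uP\zeta^2 .
\end{align*}
Using the relations above together with $\di g=0$ and $g\cdot Jg=0$, we find
\begin{align*}
I_0&=\di\big(\tfrac14u\nabla(P^2)-\tfrac14P^2g-2uP\zeta Jg\big),&
I_1&=\tfrac12\di(u^2\zeta J\nabla P)-nI_3,\\
I_2&=\di(u^3\zeta\nabla\zeta)-3I_3,&
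I_3&=\tfrac12\di(u^2\zeta^2g).
\end{align*}
By hypothesis, each $I_k$ is thus the divergence of a bounded field. We claim that
\begin{equation}\label{sos}
I:=I_0-4I_1+\tfrac43I_2+\tfrac53I_3\ \ge\ \tfrac1{12}\,uP\zeta^2 .
\end{equation}

Where $g=0$ we have $I=\frac43u^3|\nabla\zeta|^2\ge0$. Elsewhere, set
\[
\nu=\frac g{|g|},\qquad\alpha=H^T\nu,\qquad\tau=J\nu\cdot\alpha,\qquad\mu=\frac{u\nabla\zeta}{|g|}.
\]
Then $\nabla P=2|g|\alpha$, and
\begin{align*}
I_0&=uP\big(|H|^2+2|\alpha|^2-4\zeta\tau-2n\zeta^2\big),&
I_1&=uP\big(J\alpha\cdot\mu-2\zeta\tau-n\zeta^2\big),\\
I_2&=uP\big(|\mu|^2-3\zeta^2\big),&
I_3&=uP\big(\zeta\,\nu\cdot\mu+\zeta^2\big).
\end{align*}
In an orthonormal basis containing $\nu$ and $J\nu$, the $\nu$ row of $H$ is $\alpha$, and the $J\nu$ row contains the entry $J\nu\cdot H\nu=\tau-\zeta$. Hence $|H|^2\ge|\alpha|^2+(\tau-\zeta)^2$, and
\[
\frac I{uP}\ge3\big|J\alpha-\tfrac23\mu\big|^2+\tau^2+2\zeta\tau+\tfrac53\zeta\,\nu\cdot\mu+\big(2n-\tfrac43\big)\zeta^2 .
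\]
Let $s=\nu\cdot(J\alpha-\frac23\mu)=-\tau-\frac23\nu\cdot\mu$. Substituting $\nu\cdot\mu=-\frac32(s+\tau)$, we obtain
\begin{align*}
\frac I{uP}&\ge3s^2-\tfrac52\zeta s+\tau^2-\tfrac12\zeta\tau+\big(2n-\tfrac43\big)\zeta^2\\
&=3\big(s-\tfrac5{12}\zeta\big)^2+\big(\tau-\tfrac14\zeta\big)^2+\big(2n-\tfrac{23}{12}\big)\zeta^2 .
\end{align*}
This proves \eqref{sos}. Finally $2|\alpha|^2-4\zeta\tau\ge-2\zeta^2$, so that
\[
uP|H|^2\le I_0+(2n+2)\,uP\zeta^2\le I_0+12(2n+2)\,I .
\]
The right side is the divergence of a bounded field. \qed

\section{Proof of Theorems \ref{T3} and \ref{T4}}

\noindent{\it Proof of Theorem \ref{T3}.} We use three known results.
\begin{enumerate}
\item For $n\ge2$, every intrinsic Lipschitz graph in $\HH^n$ satisfies \eqref{SGL}, with a constant depending only on $n$ and its Lipschitz constant \cite{CLY1}.
\item The boundary of a chord-arc domain has big pieces of intrinsic Lipschitz graphs. That is,x each $\Delta(\xi,r)$ meets such a graph in a set of measure at least $cr^m$, with uniform constants \cite{FOR}.
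\item An Ahlfors regular set that has big pieces of Ahlfors regular sets satisfying \eqref{SGL} uniformly satisfies \eqref{SGL} itself. This is a theorem of David and Semmes \cite{DS}, extended to $\HH^n$ and to metric spaces in \cite{Ri,BHHLN}.
\end{enumerate}
Hence for $n\ge2$ every chord-arc domain satisfies \eqref{SGL}, and Theorem \ref{T1} applies. The converse is contained in Theorem \ref{T2}. The statement about graph domains follows from Lemma \ref{L:graph}, the first of these results and Theorem \ref{T1}. \qed

\medskip
We now let $n=1$ and use coordinates in which the product is
\[
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+xy').
\]
Then $X_1=\partial_x$, $X_2=\partial_y+x\partial_z$ and $\pi(x,y,z)=(y,z)$. For a function $f$ on $\R^2$, let $\Omega_f=\{x>f(y,z)\}$. If $f$ is smooth, its \emph{intrinsic gradient} is $\mathfrak Df=f_y+ff_z$.

Suppose that $f$ is smooth and $|\mathfrak Df|\le1$. On $\partial\Omega_f$ we have $(X_1+aX_2)(x-f)=1-a\,\mathfrak Df$. So a curve with velocity $X_1+a(s)X_2$, where $|a|\le\frac12$, cannot leave $\Omega_f$. Starting at the origin, such a curve is at $(1,\int_0^1a,\int_0^1sa)$ at time $1$, and these points fill a neighborhood of $(1,0,0)$ in the plane $x=1$. By dilation, there is an absolute constant $\lambda_0<1$ such that
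\begin{equation}\label{cone}
\overline{\Omega_f}\cdot\mathcal C_{\lambda_0}\subset\Omega_f .
\end{equation}
Since $\mathcal C_{\lambda_0}$ is open, \eqref{cone} passes to uniform limits of such functions $f$.

For $w=(x_0,y_0,z_0)$ and $\rho>0$, let
\[
\Pi(w,\rho)=\{(y,z):|y-y_0|<\rho,\ |z-z_0-x_0(y-y_0)|<\rho^2\},
\]
\[
\mathcal O_f(w,\rho)=\frac1{\rho^2\,|\Pi(w,\rho)|}\int_{\Pi(w,\rho)}|f(y,z+\rho^2)-f(y,z)|^2\,dy\,dz .
\]
If \eqref{cone} holds and $w\in\partial\Omega_f$, then for an absolute constant $C_3$,
\begin{equation}\label{osc}
\mathcal O_f(w,\rho)\lesssim\beta(w,r)^2\qquad\text{for }C_3\rho\le r\le2C_3\rho .
\end{equation}
Indeed, by Lemma \ref{L:graph} we can choose $C_3$ so that $\pi(\Delta(w,r))$ contains $\Pi(w,2\rho)$. On that set $|f-x_0|\lesssim\rho$, and hence $\mathcal O_f\lesssim1$. Let $\ell=a_1x+a_2y+c$ attain the infimum defining $\beta(w,r)$. If $|a_1|$ is small, the variation of $y$ over $\Pi(w,2\rho)$ forces $\beta\gtrsim1$. Otherwise \eqref{osc} follows by taking differences in $z$ of $a_1f+a_2y+c$.

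The next lemma produces a definite amount of vertical oscillation with an arbitrarily small change of the intrinsic gradient. Each bump changes the gradient by about $\varepsilon$ and adds about $\varepsilon$ to the integral of $\beta^2$. The changes of the gradient are almost orthogonal, so we can afford $1/\varepsilon$ bumps.

\begin{lemma}\label{L:block}
Let $f_0\in C_c^\infty(\R^2)$, let $S$ be a closed disc and let $\eta>0$. There are $f_*\in C_c^\infty(\R^2)$, a set $S'\subset S$ and $\eta_*>0$ with
\[
|f_*-f_0|<\eta,\qquad|\mathfrak Df_*-\mathfrak Df_0|<\eta,\qquad|S\setminus S'|<\eta,
\]
and with the following property. If $f$ satisfies \eqref{cone}, $|f|\le1$ and $|f-f_*|\le\eta_*$, then
\[
\int_0^\eta\beta(w,r)^2\,\frac{dr}r\ge c_0\qquad\text{for all }w\in\partial\Omega_f\text{ with }\pi(w)\in S' .
\]
Here $c_0>0$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $N$ be large and $\varepsilon=1/N$. Fix cutoffs with values in $[0,1]$: one $\phi\in C_c^\infty(\R^2)$ equal to $1$ on $S$, and one $\psi\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ on $[-\frac14,\frac14]$. We define $f_1,\dots,f_N=f_*$ in turn, and write $v_k=\mathfrak Df_k$.

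Given $f_k$, let $D=\partial_y+f_k\partial_z$. Solve
\[
Ds=0,\quad s(0,z)=z,\qquad\qquad D\vartheta=\sqrt{s_z},\quad\vartheta(0,z)=0 .
\]
The solutions are smooth on $\R^2$, and $s_z>0$. For a large parameter $t=t_k$, put
\[
a_k=\phi\,\psi\Big(\frac{v_k-v_0}\eta\Big),\qquad\Theta=t\vartheta+\frac{t^2s}\varepsilon,\qquad g=\frac{\varepsilon a_k}{t\sqrt{s_z}}\sin\Theta,\qquad f_{k+1}=f_k+g .
\]
As $t\to\infty$ we have $g=O(1/t)$. Since $D\Theta=t\sqrt{s_z}$ and $\Theta_z=t^2s_z/\varepsilon+O(t)$,
\begin{equation}\label{incr}
v_{k+1}-v_k=Dg+g\,\partial_zf_k+g\,g_z=\varepsilon\big(a_k\cos\Theta+a_k^2\sin\Theta\cos\Theta\big)+O(1/t).
\end{equation}
This increment is supported in the support of $\phi$. It tends weakly to $0$, as one sees by integrating by parts in $z$.

Next take $w=(x_0,y_0,z_0)$ with $|x_0|\le1$, $(y_0,z_0)\in S$ and $a_k(y_0,z_0)=1$. Define $\rho_k=\rho_k(y_0,z_0)>0$ by $\rho_k^2=\pi\varepsilon/(t^2s_z(y_0,z_0))$, where $\pi$ is now the usual number. On $\Pi(w,2\rho_k)$ we have $\rho_k^2\Theta_z=\pi+o(1)$. Thus on $\Pi(w,\rho_k)$,
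\[
g(y,z+\rho_k^2)-g(y,z)=-2\rho_k\sqrt{\varepsilon/\pi}\,\big(\sin\Theta+o(1)\big),
\]
and for each fixed $y$ the phase runs through one period, up to $o(1)$. The corresponding difference of $f_k$ is $O(\rho_k^2)$. It follows that $\mathcal O_{f_{k+1}}(w,\rho_k)\to2\varepsilon/\pi$, uniformly in $w$.

We choose $t_k$ so large that the following hold.
\begin{enumerate}
\item[(a)] The error in \eqref{incr} is at most $\varepsilon^2$, and $|\int(v_k-v_0)(v_{k+1}-v_k)|\le\varepsilon^2$.
\item[(b)] $\mathcal O_{f_{k+1}}(w,\rho_k)\ge\varepsilon/2$ for all $w$ as above.
\item[(c)] On $S$ we have $2C_3\rho_k<\eta$ and, if $k\ge1$, $2\rho_k<\rho_{k-1}$.
\item[(d)] $|g|<\eta/N$, and $|g|\le(100N)^{-1}\sqrt\varepsilon\,\min_S\rho_j$ for all $j<k$.
\end{enumerate}

Where $|v_k-v_0|\ge\eta/2$ we have $a_k=0$. So induction and (a) give $|v_k-v_0|\le\eta/2+2\varepsilon+k\varepsilon^2<\eta$ for large $N$. Also by (a),
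\[
\int|v_k-v_0|^2\le C(\phi)\,k\varepsilon^2\le C(\phi)\,\varepsilon .
\]
Hence $|S\cap\{a_k\ne1\}|\le C(\phi)\varepsilon/\eta^2$ for each $k$. Let $S'$ be the set of points of $S$ at which $a_k=1$ for at least half of the indices $0\le k<N$. For large $N$, Chebyshev's inequality gives $|S\setminus S'|<\eta$.

Finally let $\eta_*=100^{-1}\sqrt\varepsilon\,\min_k\min_S\rho_k$, and let $f$ and $w$ be as in the statement. By (b) and (d), $\mathcal O_f(w,\rho_k)\ge\varepsilon/4$ for at least $N/2$ values of $k$. By (c), the intervals $[C_3\rho_k,2C_3\rho_k]$ are disjoint and lie in $(0,\eta)$. Now \eqref{osc} gives the lower bound $cN\varepsilon=c$.
\end{proof}

\noindent{\it Proof of Theorem \ref{T4}.} Fix $0<\eta_0<1$. Start from the zero function and apply Lemma \ref{L:block} repeatedly. At stage $j\ge1$, use the disc $S_j$ of radius $j$ about the origin, and a number $\eta_j\le2^{-j}\eta_0$ that is also smaller than $2^{-j}$ times each earlier $\eta_*$.

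The resulting functions converge uniformly to a function $f$ with $|f|\le\eta_0$. Their intrinsic gradients converge uniformly and are bounded by $\eta_0$. So $\Omega=\Omega_f$ satisfies \eqref{cone}. By the characterization in \cite{ASV}, these two uniform convergences also mean that $\pO$ is an intrinsic $C^1$ surface. Its horizontal normal is parallel to $(1,-v)$, where $v$ is the limit of the intrinsic gradients, and $|v|\le\eta_0$.

By the Borel--Cantelli lemma, almost every $(y,z)$ lies in $S_j'$ for all large $j$. At the corresponding boundary point $w$, we have $\int_0^{\eta_j}\beta(w,r)^2\,dr/r\ge c_0$ for all large $j$. Since $\eta_j\to0$, Lemma \ref{L:graph} shows that
\begin{equation}\label{div}
\int_0^R\beta(w,r)^2\,\frac{dr}r=\infty\qquad\text{for $\sigma$-a.e. $w\in\pO$ and all $R>0$.}
\end{equation}

Suppose that some $\omega=\omega^{p_0}$ is not singular with respect to $\sigma$. By the differentiation theorem, $\omega(\Delta(w,r))/\sigma(\Delta(w,r))$ has a finite positive limit as $r\to0$ on a set of positive $\sigma$-measure. Choose a ball $\Delta(\xi_0,R)$ that meets this set in positive measure and is so small that $p_0\notin B(\xi_0,C_1R)$. For some $M$, condition \eqref{dens} then holds on a subset $E$ of this ball with $\sigma(E)>0$. But now \eqref{dini} contradicts \eqref{div}. \qed

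\end{document}
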